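# Extremal contractions from manifolds of any dimension with fibers of bounded dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:X\to Y$ be a contraction of a smooth variety with $-K_X$ relatively ample, and suppose that the fiber over $y$ has dimension $d$. We prove that the corank of the differential of $f$ along this fiber is bounded in terms of $d$ alone. Hence, however large $\dim X$ may be, $f$ is near $y$ a smooth family of contractions of bounded dimension. It follows that the $d$-dimensional scheme-theoretic fibers of all such contractions form a bounded family, and that the multiplicity of $Y$ at $y$ is bounded in terms of $d$.

**Contents**

- §0. Introduction
- §1. Relative base-point-freeness of $|-mK_X|$
- §2. Sections on transversal slices
- §3. Boundedness of the reduced fiber $F$
- §4. The cotangent bundle on rational curves and on surfaces
- §5. Almost triviality of $\Omega_X$ along $F$
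- §6. Proof of the bound on the corank
- §7. The scheme structure of the fiber and the singularity of $Y$
- §8. Examples

The ground field is $\mathbb C$.

## §0. Introduction

The minimal model program simplifies a projective manifold by contracting extremal rays, and one would like to know what such a contraction looks like near a fiber. Mori [Mo] answered this for 3-folds. For 4-folds, Kawamata [Ka] described the small contractions, Kachi [K] the 2-dimensional fibers of contractions onto 3-folds, and Andreatta–Wiśniewski [AW2] the birational contractions with an isolated 2-dimensional fiber. Complete lists cannot be expected in general, because they would include Fano manifolds of every dimension. For those, the substitute for a list is the boundedness theorem ([KoMiMo], see also [C]).

Two of the known results restrict the dimension of the fiber instead of that of the manifold. Ando [A] showed that an extremal contraction with fibers of dimension at most 1 is a conic bundle or the blow-up of a smooth center of codimension 2. Andreatta–Wiśniewski [AW2] described the isolated 2-dimensional fibers in every ambient dimension. In both cases no new fibers appear once the ambient dimension is large. We prove that this is so for fibers of every dimension.

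**Notation 0.1.** A *Fano–Mori contraction* is a projective morphism $f:X\to Y$ from a smooth variety such that $f_*\mathcal O_X=\mathcal O_Y$ and $L:=-K_X$ is $f$-ample. It may be birational or of fiber type, and it need not be elementary.

We fix $d\ge1$ and consider germs of such contractions at closed points $y\in Y$ whose scheme-theoretic fiber $X_y$ has dimension at most $d$. Put
$$n=\dim X,\qquad F=(X_y)_{\rm red},\qquad I=I_F,\qquad V_m=H^0(X,L^m).$$
We take $Y$ affine and shrink it freely, so that all fibers have dimension at most $d$. Cohomology groups are localized at $y$.

**Definition 0.2.** A number attached to these germs is *bounded* if it has a bound depending only on $d$. Projective schemes attached to them, possibly with morphisms and coherent sheaves, are *bounded* if they all occur in one family over a base of finite type which depends only on $d$. In particular, no bound may depend on $n$.

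The main results are the following.

**Theorem 0.3** (Reduction to bounded dimension). *There is an integer $N=N(d)$ such that every germ as in Notation 0.1 has the following properties.*

1. *At every point of $F$, the differential of $f$ has rank at least $n-N$.*
2. *If $n\ge N$, there is a morphism $g:Y\to\mathbb A^{n-N}$ with $g(y)=0$ such that $g\circ f$ is smooth and $(g\circ f)^{-1}(0)\to g^{-1}(0)$ is a Fano–Mori contraction of an $N$-fold, with the same fiber $X_y$.*

**Theorem 0.4** (Boundedness).

1. *The schemes $X_y$ are bounded. In particular, so are the number, the anticanonical degrees and the multiplicities of their components.*
2. *The multiplicity and the embedding codimension of $Y$ at $y$ are bounded.*

**Corollary 0.5.** *There is an integer $N'=N'(d)$ such that the set $\{y'\in Y\mid \dim X_{y'}\ge\dim F\}$ has dimension at least $n-N'$ at $y$. In particular, an isolated $d$-dimensional fiber can occur only if $n\le N'$.*

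**Remark 0.6.** For $Y$ a point, Theorem 0.4 is the boundedness of Fano manifolds. In a fixed dimension $n$, boundedness up to degeneration is known for klt singularities (Xu–Zhuang [XZ]) and for Fano fibration germs (Fan–Wang [FW]) whose volume is bounded below. Theorem 0.4 for fixed $n$ follows quickly from their work, as we explain in §7. The new point is the independence of $n$, that is, Theorem 0.3. Its proof does not use [XZ] or [FW].

It does use two general facts about $F$. The fiber is rationally chain connected, by the theorem of Hacon–McKernan [HM], which answers Question 0.12 of [K]. It is simply connected, by Takayama [T].

**Question 0.7.** What is the smallest possible $N(d)$? Our proof is not effective. Example 8.1 gives $N(d)\ge2d$.

Here is the plan of the proof.

In §1 we find a bounded $r$ such that $L^r$ is very ample. In §2 we show that sections of $L^m$ realize arbitrary jets on a thickened slice transversal to $F$. Only $d$ of the $n$ coordinates are truncated, and this makes the subsequent estimates independent of $n$.

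In §3 we construct an increasing family of subschemes $Z_t$ supported on $F$, all of whose functions extend to $X$. Over a bounded range of $t$, they grow from the empty set to a scheme containing the first order neighborhood of a point in $X$. We use them first to bound $F$.

In §§4–5 we show that $\Omega_X$ has a trivial subbundle of bounded corank on the seminormalization of $F$. In §6 we deduce that the $Z_t$ stay bounded unless many functions have nonzero differential along $F$. This gives Theorem 0.3. The remaining statements are proved in §7, and §8 shows that the hypotheses are needed.

**Notation 0.8.** We use the standard theory of multiplier ideals $\mathcal J(\cdot)$ and of Castelnuovo–Mumford regularity as in [L]. The log discrepancy of a valuation $u$ is written $A(u)$. An ideal $\mathcal J\subset\mathcal O_X$ is called *acyclic* if $H^i(\mathcal J\otimes L^j)=0$ for all $i>0$ and $j\ge0$. Thus $\mathcal O_X$ is acyclic.

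A construction on the geometric generic fiber of a family spreads out after a generically finite base change. By Noetherian induction, therefore, fiber products, seminormalizations, resolutions and general hyperplane sections of bounded data can be taken bounded. Kernels and extensions of bounded sheaves are bounded, and so are the dimensions of their cohomology groups. We use this without comment.

## §1. Relative base-point-freeness of $|-mK_X|$

**Assumption 1.0.** In §§1–6, $n$ is larger than a suitable constant depending on $d$. This costs nothing in Theorem 0.3. In particular $n\ge2d$ and $\dim Y>0$.

**Proposition 1.1.** *There is an integer $r=r(d)\ge2$ such that $B:=L^r$ has the following properties.*

1. *$B$ is very ample, and $\operatorname{Sym}^jV_r\to V_{jr}$ is surjective for all $j$. In particular $\Omega_X\otimes B^2$ is globally generated.*
2. *$\mathcal J\otimes B$ is globally generated for every acyclic ideal $\mathcal J$.*

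*Proof.* We follow Kollár's method [Ko1], keeping $n$ out of the estimates.

*Claim.* Let $W$ be an irreducible component of $\operatorname{Bs}|L^m|\cap F$. Then $W\not\subset\operatorname{Bs}|L^j|$ for some $j$ with $(d+2)m\le j\le(d+2)m+d$.

Choose $s_0,\dots,s_d\in V_m$ which cut out $\operatorname{Bs}|L^m|\cap F$ on $F$, and put $\mathfrak a=(s_0,\dots,s_d)+\mathfrak m_y^{n+1}\mathcal O_X$. By subadditivity of log canonical thresholds, the threshold of $\mathfrak a$ at each point of $W$ is at most $d+1+n/(n+1)<d+2$.

Take a log resolution $\pi:X'\to X$ which is an isomorphism off $V(\mathfrak a)$, and write $\mathfrak a\mathcal O_{X'}=\mathcal O(-G)$. Then $m\pi^*L-G$ is nef over $Y$, being a quotient of a sum of copies of $\mathcal O$ and $\pi^*L^m$. Choose a $\mathbb Q$-divisor $\Delta$ with the same support as $G$ and with small general positive coefficients, such that $\pi^*L-\Delta$ is ample. Put
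$$\mathcal I_c=\pi_*\mathcal O(K_{X'/X}-\lfloor cG+\Delta\rfloor).$$
Let $c<d+2$ be the first value for which $\mathcal I_c$ is nontrivial at the generic point of $W$, and let $c'$ be slightly smaller. By the generality of $\Delta$, only one coefficient jumps at $c$, and the corresponding divisor has image $W$. So $\mathcal G=\mathcal I_{c'}/\mathcal I_c$ is a torsion-free $\mathcal O_W$-module, generically equal to $\mathcal O_W$.

For $j\ge(d+2)m$, Kawamata–Viehweg vanishing kills the higher cohomology of $\mathcal I_c\otimes L^j$ and $\mathcal I_{c'}\otimes L^j$. In this range $h^0(\mathcal G\otimes L^j)$ is therefore a nonzero polynomial in $j$ of degree at most $d$. A nonzero section lifts to an element of $V_j$ not vanishing on $W$. This proves the claim.

Replacing $m$ by $((d+2)m+d)!$ thus lowers the dimension of $\operatorname{Bs}|L^m|\cap F$. After $d+1$ such steps we obtain a free $B_0=L^{m_0}$, with $m_0$ depending only on $d$.

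Cohomology on $X$ vanishes above degree $d$, so acyclic ideals are $d$-regular with respect to $B_0$. For $x\in F$, choose $d$ sections of $B_0$ which vanish at $x$ and have finitely many common zeros on $F$. Their Koszul complex, with its last term replaced by $\mathfrak m_x$, is exact off a set finite over $Y$. Hence $H^i(\mathfrak m_x\otimes B_0^j)=0$ for $i>0$ and $j\ge d$, and $\mathfrak m_x$ is $2d$-regular. Mumford's theorem now gives (1) and (2) for $B=B_0^{2d}$. ∎

From now on, degrees are taken with respect to $B$.

## §2. Sections on transversal slices

For a curve $C$ and an ideal $\mathfrak c$ not vanishing on it, let $\deg_C\mathfrak c$ be the colength of $\mathfrak c$ on the normalization of $C$.

**Lemma 2.1.** *Let $W$ be smooth and projective over $Y$, and let $\mathfrak c\subset\mathcal O_W$ be cosupported at finitely many points over $y$. Let $H$ be a line bundle with $H\cdot C\ge\deg_C\mathfrak c$ for every curve $C$ over $y$. If $M-K_W-H$ is ample, then $H^0(W,M)\to M\otimes\mathcal O_W/\mathcal J(\mathfrak c)$ is surjective.*

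*Proof.* Let $\mu$ be the blow-up of $\mathfrak c$ and $G$ its exceptional divisor. By hypothesis $\mu^*H-G$ is nef on the fiber over $y$. Put $H'=M-K_W-H$. For small $\eta>0$,
$$\mu^*(M-K_W)-G=(1-\eta)(\mu^*H-G)+\bigl(\mu^*(H'+\eta H)-\eta G\bigr)$$
is ample on that fiber, hence over a neighborhood of $y$. Vanishing on a log resolution gives $H^1(M\otimes\mathcal J(\mathfrak c))=0$. ∎

Coordinates $z_1,\dots,z_n$ at $x\in F$ are called *adapted* if $z':=(z_1,\dots,z_d)$ generates a reduction of $\mathfrak m_x\mathcal O_F$. General coordinates are adapted.

**Corollary 2.2.** *Let $\Sigma\subset F$ be a finite set such that*
$$\sum_{x\in\Sigma}\operatorname{mult}_xC\le B\cdot C\quad\text{for every curve }C\subset F.\tag{2.2.1}$$
*Choose adapted coordinates at its points. If $m\ge r(k+d)$, then*
$$V_m\longrightarrow\prod_{x\in\Sigma}\mathcal O_{X,x}/\bigl((z')^k+\mathfrak m_x^P\bigr)$$
*is surjective for every $P$.*

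Note that (2.2.1) holds for a single point.

*Proof.* Apply Lemma 2.1 with $H=B^{k+d}$ and with $\mathfrak c=(z')^{k+d}+\mathfrak m_x^Q$ at each $x\in\Sigma$. Howald's formula for monomial ideals gives $\mathcal J(\mathfrak c)\subset(z')^k+\mathfrak m_x^P$ for $Q\gg0$. ∎

The next lemma is a truncated form of the colength inequality of de Fernex–Ein–Mustață [dFEM], and is proved by their method. Put
$$\theta=\tfrac12(16\,e\,r\,d)^{-d}.$$

**Lemma 2.3.** *Let $\mathfrak a\subset\mathcal O=\mathbb C\{z_1,\dots,z_n\}$ be a nonzero ideal, let $p=8rk$, and assume*
$$\dim\mathcal O/(\mathfrak a+(z')^k)\le\kappa\,(np)^n/n!.$$

1. *The ideal $\mathcal J(\mathfrak a^{1/p})$ has order at most $\kappa/\theta$ on the $z_n$-axis. In particular it is trivial if $\kappa<\theta$.*
2. *If $\kappa<\theta/2$ and $h$ has order at most $D$ on $\{z'=0\}$, then $\mathcal J(\mathfrak a^{1/p}h^{1/2D})$ is trivial.*

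*Proof.* Order the monomials $z^a$ first by $|a'|=a_1+\dots+a_d$, then by degree, then lexicographically. Let "in" denote the lowest term. The monomials outside $\operatorname{in}\mathfrak a$ with $|a'|<k$ are linearly independent modulo $\mathfrak a+(z')^k$.

*Claim.* Let $\beta\in\mathbb R_{>0}^n$ satisfy $\beta_1=\dots=\beta_d=1$ and $\theta\prod\beta_i>\kappa$. Then $p\beta$ is interior to the Newton polyhedron of $\operatorname{in}\mathfrak a$.

Otherwise there is $w\in\mathbb R^n_{\ge0}$ with $w\cdot\beta=n$ such that $S=\{a\ge0\mid w\cdot a<np\}$ contains no exponent of $\operatorname{in}\mathfrak a$. Finiteness of the colength gives $w_i>0$ for $i>d$. Increase each of $w_1,\dots,w_d$ by 1, which only shrinks $S$. The inequality of arithmetic and geometric means now gives $\prod w_i\beta_i\le e^d$. Therefore
$$\operatorname{vol}S\ge e^{-d}\prod\beta_i\cdot(np)^n/n!.$$
For the uniform probability measure on $S$, the density of $(w_1a_1,\dots,w_da_d)$ at a point with coordinate sum $s\le k$ is
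$$\frac{n!}{(n-d)!\,(np)^d}\Bigl(1-\frac{s}{np}\Bigr)^{n-d}\ge\tfrac12(2p)^{-d}.$$
So the part of $S$ where $w_ia_i<k/d$ for all $i\le d$ has volume at least $\theta\prod\beta_i\cdot(np)^n/n!$. On this part $|a'|<k$. It is stable under decreasing coordinates, so its number of lattice points is at least its volume. This contradicts the hypothesis and proves the claim.

For (1), take $\beta=(1,\dots,1,b+1)$ with $b=\lfloor\kappa/\theta\rfloor$. Howald's formula gives $z_n^b\in\mathcal J((\operatorname{in}\mathfrak a)^{1/p})$. Choose finitely many $g_i\in\mathfrak a$ whose lowest terms generate $\operatorname{in}\mathfrak a$, and a positive integral weight $\omega$ which selects these terms. The functions $\lambda^{-\omega(g_i)}g_i(\lambda^\omega z)$ generate an ideal $\tilde{\mathfrak a}$ on $(\mathbb C^{n+1},0)$. By the restriction theorem, $z_n^b$ extends to an element of $\mathcal J(\tilde{\mathfrak a}^{1/p})$. Restricting it to a general small $\lambda$ and rescaling, we obtain an element of $\mathcal J(\mathfrak a^{1/p})$ in which $z_n^b$ occurs.

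For (2), we have $\operatorname{in}h=z^c$ with $|c'|=0$ and $|c|\le D$. Take $\beta_i=1-c_i/2D$, so that $\prod\beta_i\ge1/2$. Then $\mathcal J((\operatorname{in}\mathfrak a)^{1/p}(z^c)^{1/2D})$ is trivial. The same degeneration, applied also to $h$, finishes the proof. ∎

## §3. Boundedness of the reduced fiber $F$

**Construction 3.1.** Fix a set $\Sigma_0\subset F$ of one or two points. For rational $t>-n$ put
$$U_m(t)=\{s\in V_m\mid\operatorname{ord}_xs\ge2m(n+t)\text{ for all }x\in\Sigma_0\},$$
and let $\mathfrak a_m(t)$ be its base ideal. Define the asymptotic multiplier ideal and its scheme by
$$\mathcal J_t=\mathcal J\bigl(\mathfrak a_m(t)^{1/2m}\bigr)\quad(m\text{ sufficiently divisible}),\qquad Z_t=V(\mathcal J_t).$$
By Nadel vanishing $\mathcal J_t$ is acyclic. The schemes $Z_t$ increase with $t$. They are supported on $F$, since $U_m(t)\supset\mathfrak m_y^PV_m$ for $P\gg0$. We also have
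$$\mathcal J_t\subset\mathfrak m_x^{\lfloor t\rfloor+1}\qquad(x\in\Sigma_0,\ t\ge0),\tag{3.1.1}$$
$$\mathfrak a_m(t)\,\mathfrak a_{m'}(t')\subset\mathfrak a_{m+m'}\Bigl(\frac{mt+m't'}{m+m'}\Bigr).\tag{3.1.2}$$
Since $(n+t)^n\le e^tn^n$, counting jets gives, for $m\gg0$,
$$\dim V_m/U_m(t)\le4e^t\,(2mn)^n/n!.\tag{3.1.3}$$

In this section we apply §2 with $p=2m$ and $k=m/4r\ge d$, so that $m\ge2r(k+d)$. Fix an integer $t_0<0$ with $4e^{t_0}<\theta/2$. By Assumption 1.0, $t_0>-n$.

**Lemma 3.2.**

1. *The sum of the degrees of the irreducible components of $(Z_t)_{\rm red}$ is at most $4(d+1)e^t/\theta$.*
2. *If $x\in F$ and $\operatorname{ord}_xh\le D$, then $\mathcal J(\mathfrak a_m(t_0)^{1/2m}h^{1/2D})$ is trivial at $x$. In particular $Z_{t_0}=\emptyset$.*

*Proof.* (1) Cut the union of the $i$-dimensional components by $i$ general members of $|B|$, and call the resulting finite set $\Sigma$. As $\mathcal J_t\otimes B$ is globally generated, each point of $\Sigma$ is isolated in the base locus of the sections of $B$ vanishing on $\Sigma$. This gives (2.2.1). By Corollary 2.2,
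$$\sum_{x\in\Sigma}\dim\mathcal O_{X,x}/(\mathfrak a_m(t)+(z')^k)\le\dim V_m/U_m(t).$$
By Lemma 2.3 (1), each summand is at least $\theta(2mn)^n/n!$. Hence $|\Sigma|\le4e^t/\theta$. Now sum over $i$.

(2) Use the same inequality for $\Sigma=\{x\}$, with general coordinates, and apply Lemma 2.3 (2). ∎

**Theorem 3.3.** *The polarized schemes $(F,B)$ are bounded.*

*Proof.* Put $D=\lceil4(d+1)/\theta\rceil$, and let $x,x'\in F$. First take $\Sigma_0=\{x,x'\}$. The scheme $Z_0$ contains both points. It is connected, because $H^0(\mathcal O_{Z_0})$ is a quotient of the local ring $\mathcal O_{Y,y}$. By Lemma 3.2 (1):

(3.3.1) $x$ and $x'$ are joined by a chain of at most $D$ subvarieties of $F$, each of degree at most $D$.

Now take $\Sigma_0=\{x\}$. For $t\ge0$ put $t^+=(2D+1)t-2Dt_0$.

*Claim.* If $z\in Z_t$, then $Z_{t^+}$ contains every subvariety of $F$ through $z$ of degree at most $D$.

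Suppose that some $h\in\mathcal J_{t^+}$ has order at most $D$ at $z$. For every divisorial valuation $u$ whose center contains $z$, we then have
$$\frac{u(\mathfrak a_m(t^+))}{2m}<A(u)+u(h),\qquad\frac{u(\mathfrak a_m(t_0))}{2m}<A(u)-\frac{u(h)}{2D},$$
the second by Lemma 3.2 (2). Add $2D$ times the second inequality to the first. By (3.1.2), $\mathcal J_t$ is trivial at $z$, which is absurd.

So $\mathcal J_{t^+}\subset\mathfrak m_z^{D+1}$. A section of $B$ of order greater than $D$ at $z$ vanishes on every subvariety through $z$ of degree at most $D$. Since $\mathcal J_{t^+}\otimes B$ is globally generated, the claim follows.

Start from $x\in Z_0$ and apply the claim $D$ times along the chain (3.3.1). We get $x'\in Z_T$, where $T$ depends only on $d$. Thus $F=(Z_T)_{\rm red}$, and Lemma 3.2 (1) bounds the number and the degrees of its components. ∎

In particular the embedding dimension of $F$ is bounded at every point, and we may assume that it is less than $n$.

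**Proposition 3.4.** *$I^M\subset\mathcal J_t$ for $M=\lceil8e^t/\theta\rceil$.*

*Proof.* Multiplier ideals are integrally closed. So let $\gamma(\tau)$ be an analytic arc in $X$ centered at $x\in F$, with $\nu=\operatorname{ord}_\gamma I<\infty$. It suffices to prove $\operatorname{ord}_\gamma\mathcal J_t\le M\nu$.

A general $h\in I_x$ has order $\nu$ on $\gamma$ and nonzero differential at $x$. Reparametrize so that $h(\gamma(\tau))=\tau^\nu$, and choose adapted coordinates $z_1,\dots,z_{n-1},h$. On $W=X\times\mathbb P^1$, at $(x,0)$, use the coordinates
$$w_i=z_i-z_i(\gamma(\tau))\ \ (i<n),\qquad w_n=\tau,\qquad w_{n+1}=h-\tau^\nu.$$
Put $w'=(w_1,\dots,w_d)$ and
$$\mathfrak c=(w')^{2(k+d)}+(w_{n+1}^2)+\mathfrak m^Q.$$
Howald's formula gives $\mathcal J(\mathfrak c)\subset(w')^k+(w_{n+1})+\mathfrak m^P$ for $Q\gg P$.

Let $C\subset F\times\mathbb P^1$ be a curve through $(x,0)$. If $\tau$ is nonconstant on $C$, then $\deg_C\mathfrak c\le2\nu\deg(\tau|_C)$, because $h$ vanishes on $C$. If $\tau=0$ on $C$, then $\deg_C\mathfrak c\le2(k+d)B\cdot C$. So Lemma 2.1 applies with $H=B^{2(k+d)}\boxtimes\mathcal O(2\nu)$ to the line bundle $L^m\boxtimes\mathcal O(2\nu-1)$, whose space of sections is $V_m^{\oplus2\nu}$.

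The germ $\tilde X=\{w_{n+1}=0\}$ is smooth of dimension $n$, and we have shown
$$\dim\mathcal O_{\tilde X}/\bigl(\mathfrak a_m(t)\mathcal O_{\tilde X}+(w')^k\bigr)\le2\nu\dim V_m/U_m(t).$$
By Lemma 2.3 (1), the multiplier ideal of $(\mathfrak a_m(t)\mathcal O_{\tilde X})^{1/2m}$ has order at most $8\nu e^t/\theta$ on the $w_n$-axis. By the restriction theorem this ideal lies in $\mathcal J_t\mathcal O_{\tilde X}$. The axis is the graph of $\gamma$, so we are done. ∎

## §4. The cotangent bundle on rational curves and on surfaces

We write $\mathcal E$ for $\Omega_X$ and for its pull-backs. The rank of $\mathcal E$ is not bounded, but the next two estimates do not involve it.

**Proposition 4.1.** *Let $\gamma:\mathbb P^1\to F$ have degree $D$, and write $\gamma^*\mathcal E=\bigoplus\mathcal O(a_i)$. Then $\sum|a_i|$ is bounded in terms of $d$ and $D$.*

*Proof.* We may assume $D>0$. We have $a_i\ge-2D$ and $\sum a_i<0$. Let $\nu$ be the number of negative $a_i$. Then the positive $a_i$ have sum at most $2D\nu$, and at most $3D\nu$ of the $a_i$ are nonzero. So it suffices to bound $\nu$.

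Put $b=(d+1)D$ and $s_k=\binom{n+k-1}{k}$. The summands of $\operatorname{Sym}^k\gamma^*\mathcal E$ correspond to the $s_k$ monomials of degree $k$ in variables of weights $a_i$. The mean exponent of each variable is $k/n$. Hence at least $(1-jk/n)s_k$ monomials avoid any $j$ given variables. Let $\pi_k$ be the proportion of monomials of weight less than $-b$.

Pull back to $\mathbb P^1$ the bundle of $k$-jets of $B^{d+1}$. It is filtered by the bundles $\operatorname{Sym}^i(\gamma^*\mathcal E)(b)$ for $i\le k$, the one with $i=k$ being a subbundle. By Corollary 2.2, sections of $B^{d+1}$ realize all jets on $\{z'=0\}$ at $\gamma(0)$. So the global sections of the jet bundle span at least $(1-dk/n)s_k$ dimensions of its fiber at $0$.

Sections of the subbundle account for $(1-\pi_k)s_k$ dimensions. Since $\sum_{i<k}s_i=ks_k/n$, the quotient has at most $\frac kn s_k(b+1+2D\nu k/n)$ independent sections. Therefore
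$$\pi_k\le\frac kn\Bigl(d+b+1+\frac{2D\nu k}{n}\Bigr).\tag{4.1.1}$$

Take $k'=\lfloor n/6D\nu\rfloor$ and $k=k'+b+1$, so that $k/n\le(b+2)/\nu$. Consider products of $b+1$ variables of negative weight and $k'$ variables of weight zero. They have weight less than $-b$, and their number is at least $\nu^{b+1}s_{k'}/2(b+1)!$. For $j\ge k'$ we have $s_{j+1}/s_j\le7D\nu$. Thus
$$\pi_k\ge\frac1{2(b+1)!\,(7D)^{b+1}}.$$
Together with (4.1.1), this bounds $\nu$. ∎

**Proposition 4.2.** *Let $S\to F$ be a bounded morphism from a smooth projective surface. Then $c_2(\mathcal E)\cdot S$ is bounded above. Consequently, for a bounded line bundle $H$ on $S$,*
$$\chi(S,\mathcal E\otimes H)\ge n\,\chi(S,H)-O(1).\tag{4.2.1}$$

Here and below, $O(1)$ denotes a bounded number.

*Proof.* Choose a bounded line bundle $M$ on $S$ with $H^1(M)=H^2(M\otimes B^{-d})=0$. Spread out and reduce to a finite field. We can preserve these vanishings, the bound on the fiber dimension, and the $d$-regularity of $\mathcal O_X$ with respect to $B$.

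Let $\Phi$ be the $q$-th power Frobenius of $X$, where $q$ is a large power of the order of the field. Put $\mathcal G=\Phi_*\mathcal O_X\otimes B^{d+1}$. By Serre vanishing and the projection formula, $\mathcal G$ is 0-regular. Choose a surjection $\mathcal O^{\oplus a}\to\mathcal G$ which is also surjective on sections. The cohomology sequence and Mumford's theorem show that its kernel is $d$-regular. So there is an exact sequence
$$(B^{-d})^{\oplus a'}\to\mathcal O^{\oplus a}\to\mathcal G\to0.$$
Pulling back to $S$, we get $H^1(S,\mathcal G\otimes M)=0$. Hence $\chi(S,\mathcal G\otimes M)\ge0$.

Grothendieck–Riemann–Roch for $\Phi$ reads $\operatorname{ch}(\Phi_*\mathcal O_X)\operatorname{td}(X)=\sum_iq^{n-i}\operatorname{td}_i(X)$. Dividing by $q^n$ and letting $q\to\infty$, we obtain
$$\int_S\operatorname{ch}(M\otimes B^{d+1})\operatorname{td}(S)\operatorname{td}(X)^{-1}\ge0.$$
Now $\operatorname{td}(X)^{-1}=1-c_1/2+(2c_1^2-c_2)/12+\cdots$, and $c_1=B/r$. So the integral equals $-c_2\cdot S/12+O(1)$. This proves the first assertion, and (4.2.1) is Riemann–Roch. ∎

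## §5. Almost triviality of $\Omega_X$ along $F$

**Definition 5.1.** Let $T\to F$ be a bounded morphism from a connected reduced projective scheme. We say that $\mathcal E$ is *almost trivial on $T$* if there is an exact sequence of vector bundles on $T$
$$0\to\mathcal O_T^{\oplus n'}\to\mathcal E\to\mathcal R\to0$$
with $\operatorname{rk}\mathcal R$ bounded.

The aim of this section is:

**Theorem 5.2.** *$\mathcal E$ is almost trivial on the seminormalization $\bar F$ of $F$.*

**Lemma 5.3.**

1. *If $\mathcal E$ is almost trivial on $T$, then $\mathcal R$ is bounded. Hence every evaluation map $H^0(T,\mathcal E)\to\mathcal E\otimes\mathbb C(z)$ has bounded kernel and cokernel.*
2. *If the evaluation maps have bounded cokernel at all points, then $\mathcal E$ is almost trivial on $T$. If $T$ is smooth, one point suffices.*

*Proof.* (1) The bundle $\mathcal R\otimes B^2$ is generated by $\operatorname{rk}\mathcal R+\dim T$ sections, and its determinant is numerically a bounded multiple of $B$. So it is induced by a map to a bounded Grassmannian whose graph has one of finitely many Hilbert polynomials.

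(2) If all the cokernels have dimension at most $c$, then $n-c-\dim T$ general sections are everywhere independent.

Suppose that $T$ is smooth and that $n-c$ sections are independent at one point. Complete them to a generic basis by $c$ sections of $\mathcal E\otimes B^2$. The determinant is a nonzero section of $L^{2rc-1}$. Its order at any point is bounded, and it bounds the corank there. ∎

Let
$$\widehat Y=\operatorname{Spec}\bigoplus_{m\ge0}V_m,$$
with vertex $o$ over $y$. The total space of $K_X$ has trivial canonical bundle, so it is a crepant resolution of $\widehat Y$, and $\widehat Y$ is klt. The reduced fiber of this resolution over $o$ is $F$. Fibers of resolutions of klt singularities are rationally chain connected [HM] and simply connected [T, Theorem 1.1]. So $F$ has both properties.

**Lemma 5.4.** *Any two points of $F$ are joined by a chain of boundedly many rational curves of bounded degree.*

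*Proof.* Let $C\subset F$ be a rational curve through $z\ne z'$. The deformations of its normalization map which fix $z$ have dimension at least $L\cdot C$. They stay in $F$, so fixing $z'$ imposes at most $d$ further conditions. If $L\cdot C\ge d+2$, the curve therefore breaks with both points fixed [Ko2, II.5].

Let $R\subset F\times F$ consist of the pairs joined by a stable map of genus 0 and degree at most $r(d+1)$. This relation is reflexive, symmetric, and closed in families. We have just seen that $\bigcup_kR^k=F\times F$, and we must bound the $k$ that is needed. By Theorem 3.3 and Noetherian induction, it suffices to do so over a dense open subset of an irreducible parameter space, after a generically finite base change.

In the geometric generic fiber, choose a closed subset $W$ such that $R^k(W)$ is the whole fiber for some $k$. Take $\dim W$ minimal, and then the number of components of that dimension minimal.

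If $W$ is finite, each $F$ over an open set is covered by $|W|$ closed sets $R^k(w)$. As $F$ is connected, $R^{2k|W|}=F\times F$.

Suppose $\dim W>0$. Let $W_1$ be a component of top dimension, put $R'=R^{2k+1}\cap(W\times W)$, and let $\Gamma$ be a component of $R'$ with $p_1(\Gamma)=W_1$. Then $p_2(\Gamma)=W_1$, since otherwise we could replace $W_1$ by $p_2(\Gamma)$. Also $\dim\Gamma=\dim W_1$. Indeed, otherwise every fiber of $p_1|_\Gamma$ would meet the preimage under $p_2$ of a hyperplane section of $W_1$, and we could replace $W_1$ by that section.

These properties persist in the closed fibers over an open set. In such a fiber, $R'$ generates the equivalence relation induced by $R$ on $W$, and the class in $W$ of a very general point of $W_1$ is countable. So none of our fibers $F$ lies over this open set. ∎

**Lemma 5.5.** *Let $S\to F$ be bounded, where $S$ is a smooth projective surface fibered over a curve, with general fiber $\mathbb P^1$ and with a section $\sigma$. If $\mathcal E$ is almost trivial on $\sigma$, then it is so on $S$.*

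*Proof.* We use the following remark. A subsheaf of rank $c$ in a sum of copies of a line bundle $H$ embeds in $H^{\oplus c}$, so it has at most $c\,h^0(H)$ independent sections. Let $c$ bound $\sum|a_i|$ on a general fiber (Proposition 4.1).

We have $H^0(\mathcal E(-k\sigma))=0$ for $k>c$. For $1\le k\le c$, the sections of $\mathcal E(-k\sigma)$ span on $\sigma$ a subsheaf of rank at most $c$. It has boundedly many sections, by the remark and the hypothesis on $\sigma$. Thus $h^0(\mathcal E(-\sigma))$ is bounded.

The divisor $K_S+\sigma$ has degree $-1$ on the fibers, so the sections of $\mathcal E^*(K_S+\sigma)$ span a subsheaf of rank at most $c$. Since $\mathcal E^*$ embeds in a sum of copies of $B^2$, the remark and Serre duality bound $h^2(\mathcal E(-\sigma))$.

Finally $\chi(\mathcal O_S(-\sigma))=0$, so (4.2.1) bounds $h^1(\mathcal E(-\sigma))$. Hence a subspace of bounded codimension in $H^0(\sigma,\mathcal E)$ extends to $S$, and Lemma 5.3 applies. ∎

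**Lemma 5.6.** *Let $T\to F$ be bounded, with $T$ smooth, projective and irreducible, and let $T^0\subset T$ be dense and open. Suppose that $\mathcal E$ is almost trivial on all bounded smooth irreducible curves in $T$ which meet $T^0$. Then it is almost trivial on $T$.*

*Proof.* We use induction on $\dim T\ge2$. Choose a bounded very ample $H$ with $H^1(T,kH)=0$ for all $k\ne0$. The bundle $\mathcal E$ is almost trivial on a general $D\in|H|$. As above, it is enough to bound $h^1(\mathcal E(-H))$.

Suppose $\dim T=2$. Take a general $C\in|2H|$ and filter sections by their order along $C$. Since $\mathcal E$ is almost trivial on $C$, we get $h^0(\mathcal E(-H))=O(1)$ and
$$h^0(\mathcal E^*(K_T+H))\le n\sum_{k\ge0}h^0\bigl(C,(K_T+H-kC)|_C\bigr)+O(1).$$
The sum equals $h^0(K_T+H)=\chi(-H)$, because $H^1(K_T-(2k+1)H)=0$ for $k\ge0$. Now (4.2.1) bounds $h^1(\mathcal E(-H))$.

Suppose $\dim T\ge3$. Serre vanishing on $T$ and Kodaira vanishing on $D$ give
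$$h^1(\mathcal E(-H))\le\sum_{k\ge1}h^1(D,\mathcal E(-kH))\le\sum_{k\ge1}h^1(D,\mathcal R(-kH)).$$
The last sum is bounded, since $\mathcal R$ is a bounded vector bundle and $\dim D\ge2$. ∎

**5.7. Proof of Theorem 5.2.** Fix $x\in F$. By Lemma 5.4, the parametrized chains which start at $x$ and have suitably bounded length and degree form a scheme of finite type surjecting onto $F$. So there are bounded smooth projective varieties $T_i\to F$ which together cover $F$, and over a dense open $T_i^0\subset T_i$ a family of chains joining $x$ to the image point.

Let $C\subset T_i$ be a bounded smooth curve meeting $T_i^0$. Each link of the chain gives a rational map $C\times\mathbb P^1\dashrightarrow F$, which we resolve. Starting from the constant section at $x$, repeated use of Lemma 5.5 shows that $\mathcal E$ is almost trivial on $C$. By Lemma 5.6 it is almost trivial on $T_i$. Let $\Gamma_i\subset H^0(T_i,\mathcal E)$ be the space of sections of the trivial subbundle.

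It remains to descend. Put $T=\coprod T_i$. For $a=0,1,2$, let $T_{(a)}$ be the reduced $(a+1)$-fold fiber product of $T$ over $F$. Regular functions on $T$ which are constant on the fibers descend to the seminormalization. Hence
$$H^0(\bar F,\mathcal E)=\ker\bigl(H^0(T,\mathcal E)\rightrightarrows H^0(T_{(1)},\mathcal E)\bigr).\tag{5.7.1}$$

Let $K$ be the 2-dimensional complex whose $a$-simplices are the connected components of $T_{(a)}$. It is connected, and it is one of finitely many complexes. It is also simply connected. Indeed, a local system of sets on $K$ defines a covering of $F$, whose fiber at $z$ consists of the compatible choices over the points of $T$ above $z$. This is locally trivial, because near $z$ only those components of $T_{(a)}$ occur which meet the fiber over $z$. The covering is trivial since $F$ is simply connected, and hence so is the local system.

The space $\Gamma_i$ embeds with bounded codimension in $H^0(\sigma,\mathcal E)$ for every simplex $\sigma$ with vertex $i$, by Lemma 5.3 (1). So each edge identifies subspaces of bounded codimension in the spaces $\Gamma_i$, $\Gamma_j$ at its ends. On each 2-simplex, these identifications satisfy the cocycle relation wherever they are defined.

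Transport sections from a vertex $i$ along a spanning tree. Compatibility on each remaining edge follows from boundedly many cocycle relations, so it holds on a subspace of bounded codimension in $\Gamma_i$. By (5.7.1) this subspace comes from $H^0(\bar F,\mathcal E)$. As $i$ is arbitrary, Lemma 5.3 (2) completes the proof. ∎

## §6. Proof of the bound on the corank

Call a germ *minimal* if the differential of $f$ has rank at most $d$ at some point of $F$. The next lemma is a form of the vertical slicing of Andreatta–Wiśniewski [AW1].

**Lemma 6.1.** *If the germ is not minimal, then for a general $g\in\mathfrak m_y$ the function $g\circ f$ is smooth along $F$. Moreover $\{g\circ f=0\}\to\{g=0\}$ is a Fano–Mori contraction with fiber $X_y$.*

*Proof.* Vanishing of the differential at a given point of $F$ imposes at least $d+1$ conditions on $g$, while $\dim F\le d$. This gives the first assertion. The second follows from adjunction and $R^1f_*\mathcal O_X=0$. ∎

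So we have to bound $n$ for minimal germs. We use Construction 3.1 with $\Sigma_0=\{x\}$.

**Lemma 6.2.** *There is a rational number $\delta\in(0,1)$, depending only on $d$, with the following property. For $t_0\le t\le1$ and $t'=(1-\delta)t+2\delta$, the $\mathcal O_X$-module structure of*
$$\mathcal Q=\mathcal J_t/\mathcal J_{t'}$$
*comes from an $\mathcal O_{\bar F}$-module structure.*

*Proof.* By Theorem 3.3, boundedly many sections of $B$ define a morphism $\phi:X\to\mathbb P^b$ which embeds $F$. Including a nonzero section that vanishes on $F$, we may assume $\phi(X)\not\subset\phi(F)$. Take a bounded log resolution $P\to\mathbb P^b$ of the ideal of $\phi(F)$. Let $D_P$ be the resulting divisor and $E=(D_P)_{\rm red}$. There is a rational $\varepsilon\in(0,1)$, depending only on $d$, with $\varepsilon D_P\le E$. By Proposition 3.4, $I^M\subset\mathcal J_2$ for an $M$ depending only on $d$. Put $\delta=\varepsilon/M$.

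Take $m$ sufficiently divisible. Let $\pi:X'\to X$ be a log resolution of $I$, $\mathcal J_t$, $\mathfrak a_m(t)$ and $\mathfrak a_m(t')$ which maps to $P$. Write $I\mathcal O_{X'}=\mathcal O(-D)$ and $\mathcal J_t\mathcal O_{X'}=\mathcal O(-G)$, and put $D'=\lceil\varepsilon D\rceil$.

The pull-back of $E$ is an integral divisor which is at least $\varepsilon D$. So the morphism $D'\to F$ factors through $E$. As $E$ is seminormal, it factors through $\bar F$.

Let $\Lambda_t\ge\Lambda_{t'}$ be the usual divisors on $X'$ with $\pi_*\mathcal O(\Lambda_t)=\mathcal J_t$ and $\pi_*\mathcal O(\Lambda_{t'})=\mathcal J_{t'}$. By (3.1.2), every divisorial valuation $u$ satisfies
$$\frac{u(\mathfrak a_m(t'))}{2m}<(1-\delta)\bigl(A(u)+u(\mathcal J_t)\bigr)+\delta\bigl(A(u)+Mu(I)\bigr)\le A(u)+u(\mathcal J_t)+\varepsilon u(I).$$
This gives $-G-D'\le\Lambda_{t'}$. Therefore
$$\mathcal M=\bigl(\mathcal O(-G)+\mathcal O(\Lambda_{t'})\bigr)/\mathcal O(\Lambda_{t'})$$
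is an $\mathcal O_{D'}$-module. The numerator lies between $\mathcal O(-G)$ and $\mathcal O(\Lambda_t)$, so its direct image is $\mathcal J_t$. By local vanishing $\pi_*\mathcal M=\mathcal Q$, and the lemma follows. ∎

**Proposition 6.3.** *Consider only minimal germs, and let $t,t'$ be as in Lemma 6.2. If $(Z_t,B)$ is bounded, then so is $(Z_{t'},B)$.*

*Proof.* Put $\mathfrak p=\mathcal J_t\cap I$ and $Z=V(\mathfrak p)=Z_t\cup F$. In an embedding of $X$ by $B$, both $Z_t$ and $F$ have bounded linear span. So the pair $F\subset Z$ is bounded. With $\mathcal C=\mathfrak p\otimes\mathcal O_{\bar F}$, the conormal sequence gives an exact sequence on $\bar F$:
$$0\to\mathcal K\to\mathcal C\to\mathcal E\to\Omega_Z\otimes\mathcal O_{\bar F}\to0.\tag{6.3.1}$$
Here $\mathcal K$ is the cohomology in degree $-1$ of the pull-back of the cotangent complex of $Z$. It does not depend on the smooth ambient variety. So both outer terms are bounded, and for $0\le j\le d$:

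(6.3.2) $H^0(\mathcal C\otimes B^j)\to H^0(\bar F,\mathcal E\otimes B^j)$ has bounded kernel and cokernel.

Combining this with Theorem 5.2 and Lemma 5.3 (1), we get:

(6.3.3) $H^0(\mathcal C)\otimes H^0(\bar F,B^j)\to H^0(\mathcal C\otimes B^j)$ has bounded cokernel.

By Lemma 6.2, the map $\mathfrak p\to\mathcal Q$ factors through an $\mathcal O_{\bar F}$-linear map $\mathcal C\to\mathcal Q$. Since $\mathcal J_{t'}$ is acyclic and $\mathcal J_t/\mathfrak p\subset\mathcal O_F$:

(6.3.4) The composite $H^0(X,\mathfrak p\otimes B^j)\to H^0(\mathcal C\otimes B^j)\to H^0(\mathcal Q\otimes B^j)$ has bounded cokernel.

Now we use minimality. At some point of $F$, the differentials of global functions span at most $d$ dimensions. By Theorem 5.2 and Lemma 5.3 (1), they therefore span a subspace of bounded dimension in $H^0(\bar F,\mathcal E)$. By (6.3.2), the image of $H^0(X,\mathfrak p)$ in $H^0(\mathcal C)$ has bounded dimension. So (6.3.4) for $j=0$ bounds $h^0(\mathcal Q)$. Then (6.3.3) and (6.3.4) give
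$$h^0(\mathcal Q\otimes B^j)\le h^0(\mathcal Q)\,h^0(\bar F,B^j)+O(1)=O(1)\qquad(0\le j\le d).$$
Hence $h^0(Z_{t'},B^j)$ is bounded for $0\le j\le d$. By acyclicity these are values of the Hilbert polynomial, which has degree at most $d$. So $Z_{t'}$ lies in one of finitely many Hilbert schemes. ∎

**6.4. Proof of Theorem 0.3.** Consider minimal germs. We start from $Z_{t_0}=\emptyset$. Each application of Proposition 6.3 increases $t$ by at least $\delta$. After boundedly many steps we find that $Z_t$ is bounded for some $t\ge1$. By (3.1.1), its tangent space at $x$ has dimension $n$. Hence minimal germs have $n\le N$, for some $N=N(d)$. We take $N$ larger than the constant of Assumption 1.0.

If $n>N$, we can thus apply Lemma 6.1 exactly $n-N$ times. Lifting the successive functions to $Y$ gives the morphism $g$ of (2), and (1) follows. ∎

## §7. The scheme structure of the fiber and the singularity of $Y$

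The weighted volume of the germ, introduced by Sun–Zhang [SZ], is in the normalization of [FW]
$$\mathbf W=\inf_v\int_0^\infty e^{A(v)-t}\,\mathrm d\varphi_v(t),\qquad\varphi_v(t)=\lim_m\frac{n!}{m^n}\dim V_m/\{s\mid v(s)\ge mt\}.$$
Here $v$ runs over the valuations centered on $F$ with $A(v)<\infty$. We need two results.

- The local volume of the cone satisfies $\widehat{\operatorname{vol}}(o,\widehat Y)\ge\mathbf W$ [FW, Theorem 1.4].
- Klt singularities of a fixed dimension whose local volume is at least a fixed positive number have bounded embedding dimension [XZ, Theorem 1.3].

**Lemma 7.1.** *If $n=N$, the embedding dimension of $\widehat Y$ at $o$ is bounded.*

*Proof.* Let $x$ be a closed point of the center of $v$. Then $v\le A(v)\operatorname{ord}_x$, by Izumi's inequality on a smooth variety. If $r$ divides $m$, the sections of $L^m$ realize all jets of order $m/r<m$ at $x$. Hence $\varphi_v(A(v))\ge r^{-n}$, and so $\mathbf W\ge r^{-N}$. Now apply the two quoted results. ∎

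**7.2. Proof of Theorem 0.4.** By multiplying with an affine space, or by slicing as in Theorem 0.3, we may assume $n=N$. Neither operation changes $X_y$, and neither decreases the multiplicity or the embedding codimension of $(Y,y)$.

By Lemma 7.1, the graded algebra $\bigoplus V_m/\mathfrak m_yV_m$ has boundedly many generators. So $V_r$ is generated by boundedly many sections, and they embed $X$ in $\mathbb P^b\times Y$ with $b$ bounded. The ideal of $X$ is $(d+1)$-regular, by Proposition 1.1 (1) and the acyclicity of $\mathcal O_X$. Therefore the scheme $X_y\subset\mathbb P^b$ is cut out by forms of degree $d+1$. This proves (1).

Lemma 7.1 also bounds the embedding dimension of $(Y,y)$. Since $Rf_*\mathcal O_X=\mathcal O_Y$, the variety $Y$ has rational singularities [Kv]. By the Briançon–Skoda theorem for such singularities [LT], a minimal reduction of $\mathfrak m_y$ contains $\mathfrak m_y^{N}$. So the multiplicity is at most $\dim\mathcal O_Y/\mathfrak m_y^{N}$, which is bounded. This proves (2). ∎

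**7.3. Proof of Corollary 0.5.** We may assume $n\ge N$. Let $X_0$ be the central fiber of the smooth morphism $X\to\mathbb A^{n-N}$, and let $\mathcal C_0$ be the conormal sheaf of $F$ in $X_0$. The bundle $\Omega_{X_0}|_F$ has bounded rank, so it is bounded by the argument of Lemma 5.3 (1). The conormal sequence then shows, as for (6.3.1), that $\mathcal C_0$ is bounded.

The reduced scheme $F$ is generically a local complete intersection. By [Ko2, I.2.15], the relative Hilbert scheme of $X/\mathbb A^{n-N}$ has dimension at least
$$n-N+\dim\operatorname{Hom}(\mathcal C_0,\mathcal O_F)-\dim\operatorname{Ext}^1_F(\mathcal C_0,\mathcal O_F)$$
at $[F]$. Its fiber over $0$ has dimension at most $\dim\operatorname{Hom}(\mathcal C_0,\mathcal O_F)$ there. So $F$ deforms over a subvariety of bounded codimension in $\mathbb A^{n-N}$.

Each deformation is proper, so it has finite image in the affine variety $Y$, and gives a fiber of dimension at least $\dim F$. As $Y$ may be taken arbitrarily small, the corollary follows. ∎

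## §8. Examples

**Example 8.1.** Take the product of $d$ copies of the conic bundle $\{x_1x_2=tx_0^2\}\to\mathbb A^1$. The fibers have dimension $d$, the total space has dimension $2d$, and the differential vanishes at a point. So $N(d)\ge2d$.

**Example 8.2.** Let $d\ge2$, let $Y$ be the vector space of forms of degree $d$ on $\mathbb P^d$, and let $X\subset\mathbb P^d\times Y$ be the universal hypersurface. Then $X$ is smooth and $-K_X=\mathcal O(1)$. The fiber over the origin is an isolated $\mathbb P^d$. So $N'(d)\ge\binom{2d}{d}+d-1$.

**Example 8.3.** Let $C$ be a smooth projective curve with an involution $\iota$, and consider
$$X=(C\times\mathbb A^k)/(\iota,-1)\longrightarrow Y=\mathbb A^k/\pm1\qquad(k\ge2).$$
All fibers are curves. The differential vanishes at a general point of the central fiber, and $Y$ has multiplicity $2^{k-1}$.

If $C$ is elliptic and $\iota$ is a translation, then $X$ is smooth and $K_X$ is numerically trivial. If $C=\mathbb P^1$, then $-K_X$ is relatively ample and $X$ has just two singular points, both terminal. So in Theorems 0.3 and 0.4, "ample" cannot be weakened to "nef", and "smooth" cannot be weakened to "terminal".
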